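# Control of a Vlasov–Maxwell plasma by exterior currents

Claude

*Autonomous unpublished manuscript*

## Global approximate controllability in the light crossing time

**Abstract.** We study a collisionless plasma in a spherical vessel, governed by the three dimensional relativistic Vlasov–Maxwell system. The only control is an electric current in a thin shell around the vessel. By Liouville's theorem the distribution function stays equimeasurable with its initial value. We prove that this is the only obstruction to approximate controllability. Any smooth state can be steered arbitrarily close to any state with an equimeasurable distribution function, and no particle touches the wall on the way. No smallness or symmetry is assumed. Every time longer than the light crossing time of the vessel suffices, and this threshold is sharp. As consequences, every such plasma can be confined for all time, and the infimum of the tracking problem is given by an explicit formula.

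*Keywords*: Vlasov–Maxwell system, controllability, plasma confinement, ponderomotive force, rearrangements.

## 1 Introduction

With an external current $J$, the relativistic Vlasov–Maxwell system reads

$$
\begin{cases}
\partial_t f+v\cdot\nabla_x f+(E+v\times B)\cdot\nabla_p f=0,\qquad v=p/\sqrt{1+|p|^2},\\
\partial_tE-\operatorname{curl}B=-j_f-J,\qquad \partial_tB+\operatorname{curl}E=0,\\
\operatorname{div}E=\rho_f,\qquad \operatorname{div}B=0 .
\end{cases}\tag{1}
$$

Here $f=f(t,x,p)\ge0$ is the phase space density of one species of particles, $\rho_f=\int f\,dp$ and $j_f=\int vf\,dp$. For $J=0$, local existence goes back to Wollman [19]. Glassey and Strauss [7] showed that solutions continue as long as momenta stay bounded. Global existence for large data was obtained in the recent preprint [14].

Knopf [11] asked how closely an external magnetic field can bring a Vlasov–Poisson plasma to a desired distribution, and proved that an optimal field exists. Knopf and Weber [12] treated fields of fixed coils, and Weber [18] treated exterior currents in (1). These results do not say which distributions can be approached.

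The controllability theorems of Glass [5] and of Glass and Han-Kwan [6] use a different control, a source that creates and absorbs particles. For (1) they are two dimensional and local. Cissé and Boutayeb [4] study control by currents for a reduced model near a Gaussian equilibrium. Kazandjian, Pozzoli and Sigalotti [9] reach all equimeasurable densities for linear Liouville equations, which have no self-consistent field.

We let the plasma lie in the ball $\Omega=B_R$ and the current in a shell $\Omega_c=\{R<|x|<R_1\}$, where $R_1>R$ is arbitrary. We show the following.

- In any time $T>2R$, a state can be steered arbitrarily close to another one if and only if their distribution functions are equimeasurable. The plasma stays inside $\Omega$, and the electromagnetic field is controlled as well. This fails for $T<2R$ (Theorem 12).
- Every state can be confined to $\Omega$ for all time (Corollary 13).
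- The infimum of $\|f(T)-f_d\|_{L^2}$ over all controls is the distance between the decreasing rearrangements of $f(0)$ and $f_d$ (Theorem 14).

The main difficulty is that an exterior current produces only vacuum fields inside the vessel. Such fields cannot cancel the field of the plasma, and they arrive with a delay. We first solve the problem with arbitrary external fields that respect this delay (Section 3). We then imitate them by vacuum fields (Section 4). An arbitrary field is approximately a sum of beams moving at the speed of light. By Runge's theorem, a beam can be replaced by thin vacuum pulses that are correct except near a grid, where they are huge. We keep almost all particles off the grid with barriers made of high frequency light.

Several tools are classical. The barriers use the ponderomotive mass shift (Kibble [10]), which we justify by the singular systems of Joly, Métivier and Rauch [8] and Schochet [16]. Field estimates use the representation of [7] and a change of variables due to Pallard [15]. Conjugating the drift by short pulses and dilations is a method of geometric control, see [2, 9]. Lemma 9 is a dual relative of support theorems for the light ray transform [17].

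## 2 Notation and preliminaries

We write $z=(x,p)$, $Q=[0,T]\times\overline\Omega$, $F=(E,B)$ and $L_vF=E+v\times B$. When convenient, $F$ is identified with $E+iB$. A *vacuum field* is a smooth solution of the source-free Maxwell equations on $[0,T]\times\mathbb R^3$; no decay is required. The symmetric decreasing rearrangement of $f$ is $f^*$, so $f$ and $g$ are equimeasurable iff $f^*=g^*$. The map $f\mapsto f^*$ is nonexpansive in $L^1$ and $L^2$ [1, Thm. 3.5].

**Definition 1.** A *state* is a pair $(f,F)$ with $0\le f\in C_c^\infty(\Omega\times\mathbb R^3)$, $F\in H^\infty(\mathbb R^3)$, $\operatorname{div}E=\rho_f$ and $\operatorname{div}B=0$. A divergence-free $J\in C_c^\infty(]0,T[\times\Omega_c)$ is *admissible* for a state if (1) with this datum has a smooth solution on $[0,T]$ with $f\in C_c^\infty([0,T]\times\Omega\times\mathbb R^3)$.

**Theorem 2** ([14, Thm. 1.1]). *For $J=0$, every state launches a unique global smooth solution of (1). Its distribution function has compact support on bounded time intervals.*

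This theorem is used only in Lemma 6, on a time interval slightly longer than $R$.

We will work with an auxiliary system containing an arbitrary external field $G(t,x)$ and a variable squared mass $\mu(t,x)\ge1$:

$$
\begin{cases}
\partial_tf+v\cdot\nabla_xf+\big(L_v(F+G)-\nabla_x\gamma\big)\cdot\nabla_pf=0,\qquad \gamma=\sqrt{\mu+|p|^2},\quad v=p/\gamma,\\
F\text{ solves Maxwell's equations with sources }\rho_f,\ j_f .
\end{cases}\tag{2}
$$

The function $\mu$ is smooth on $[0,T]\times\Pi$ for an open set $\Pi\subset\Omega$. The field $G$ is smooth on $Q$; in Section 3 it may jump at finitely many times. *Solutions* are smooth between such times, start from the given state $(f_0,F_0)$, and have $f$ compactly supported in $[0,T]\times\Pi\times\mathbb R^3$.

The characteristic flow preserves volume, and $\dot\gamma=v\cdot L_v(F+G)+\partial_t\mu/2\gamma$. We denote by $a=\dot v$ the acceleration along characteristics. For a fixed $R'<R$, the *output* of a solution is $(f(T),F(T)+G(T))$ restricted to $|x|<R'$. It is measured in $L^1\times L^2$.

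**Lemma 3.**

(a) *System (2) is locally well posed. Suppose that a solution exists on $[0,T]$. Small perturbations of the data in $H^k$, with support in a fixed compact set, and of $G$ in $L^1(0,T;C^k)$, with $k$ large, give nearby solutions on $[0,T]$.*

(b) *With $r=|y-x|$, $\omega=(y-x)/r$ and kernels $k_1,k_2$ that are smooth for $|v|<1$,*
$$
F(t,x)=F_{\rm data}(t,x)+\int_{r\le t}\int\Big(\frac{k_1(\omega,v)f}{r^2}+\frac{k_2(\omega,v)\,af}{r}\Big)(t-r,y,p)\,dp\,dy. \tag{3}
$$
*The term $F_{\rm data}$ depends only on the initial state and on $\mu(0,\cdot)$.*

(c) *A solution continues as long as $\operatorname{supp}f$ stays in a compact subset of $\Pi\times\mathbb R^3$.*

(d) *Measure a set of characteristics by the volume of its initial values. Those meeting a piecewise smooth hypersurface $\mathcal H\subset Q$ with $|p|\le P$ have measure at most $CP^3|\mathcal H|$. If a set $\mathcal E$ has measure $m$, then $\sigma=\int_{|p|\le P}1_{\mathcal E}\,dp$ satisfies $\int_{r\le t}\sigma(t-r,y)\,dy\le C(P)m$.*

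Put $\mathcal W_ih(t,x)=\int_{r\le t}h(t-r,y)r^{-i}dy$ and $u=t-x_3$.

**Lemma 4.** *All functions below are nonnegative, and $t\le T$.*

(a) *If $\sigma\le C$ and $\int_{r\le t}\sigma(t-r,y)dy\le m\le1$, then $\mathcal W_1\sigma+\mathcal W_2\sigma\le C'm^{1/3}$.*

(b) *$\mathcal W_1[\lambda(t)h(u)]=2\pi\int_0^t\lambda(t-r)\int_0^{2r}h(u-s)\,ds\,dr$.*

(c) *$\mathcal W_1\mathcal W_1h\le2\pi\|h\|_{L^1_{t,x}}$.*

(d) *If $|\dot X|\le v_1<1$, the part $r>\varrho$ of $\int_0^T\mathcal W_1h(t,X(t))\,dt$ is at most $\|h\|_{L^1_{t,x}}/(\varrho(1-v_1))$.*

**Lemma 5.** *Let $\mathcal O\subset\mathbb R^6$ be bounded, open and convex, and let $0\le f,g\in C_c(\mathcal O)$. Then $\inf_\Phi\|f\circ\Phi^{-1}-g\|_{L^2}=\|f^*-g^*\|_{L^2}$, where $\Phi$ runs through the volume preserving diffeomorphisms with compact support in $\mathcal O$.*

These three lemmata are proved in the appendix.

Finally, let $y=(x_1,x_2)$ denote the transverse position when null coordinates are used, and let $\ell=\gamma-p_3>0$. Then $dt/du=\gamma/\ell$ and $2\gamma=\ell+(\mu+|p_\perp|^2)/\ell$. For the total field $(E,B)$ put $D=E_\perp+e_3\times B$. The characteristic system of (2) becomes

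$$
\begin{aligned}
\frac{dy}{du}&=\frac{p_\perp}{\ell},\qquad
\frac{dp_\perp}{du}=E_\perp+\frac1\ell\Big(p_3D+B_3\,p_\perp\times e_3-\tfrac12\nabla_y\mu\Big),\\
\frac{d\ell}{du}&=-E_3+\frac1\ell\Big(p_\perp\cdot D+\tfrac12(\partial_t+\partial_3)\mu\Big).
\end{aligned}\tag{4}
$$

## 3 Steering by arbitrary external fields

In this section $\mu=1$. We may prescribe the total field, solve the linear Vlasov equation, compute $F$ from $f$, and define $G$ as the total field minus $F$. The point is to make $G$ vanish on the cones

$$\mathcal C_0=\{t+|x|\le R+\delta\},\qquad \mathcal C_T=\{T-t+|x|\le R+\delta\}.$$

**Lemma 6.** *Let $(f_0,F_0)$ be a state, let $\delta>0$ be small and $t_1=R+3\delta$. There is a smooth $G$ vanishing on $\mathcal C_0$ such that (2) has a solution on $[0,t_1]$ with $\operatorname{supp}f(t_1)\subset B_\delta\times\mathbb R^3$.*

**Proof.** Let $(f^\circ,F^\circ)$ be the uncontrolled solution of Theorem 2. Put $t_*=R+4\delta$, $c=(R+\delta)/t_*$ and $b=-x/(t_*-t)$, and fix $c'\in\,]c,1[$. Let $V=V_0(|b|)$, where $V_0\ge0$ is smooth and vanishes on $[0,c]$. We prescribe the total field $F^\circ+(-\nabla V,0)$. Since $V=0$ on $\mathcal C_0$, finite speed of propagation gives $f=f^\circ$, $F=F^\circ$ and $G=0$ there.

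We have $\partial_tV+b\cdot\nabla V=0$. Hence $H=\gamma-b\cdot p+V$ satisfies
$$\dot H=(v-b)\cdot L_vF^\circ-p\cdot(\partial_tb+v\cdot\nabla b)$$
along characteristics. As long as $|b|\le c'$, we have $H\ge(1-c')\gamma+V$ and $|\dot H|\le CH$, with $C$ independent of $V_0$. Initially $|b|<c$ on $\operatorname{supp}f_0$. So if $V_0(c')$ is large enough, no particle reaches $|b|=c'$.

If $f_0$ is supported in $|x|\le R_0<R$, every particle therefore satisfies $|x|\le R_0+t$ and $|x|<t_*-t$. This keeps it in $\Omega$ when $4\delta<R-R_0$, and it gives $|x|<\delta$ at time $t_1$. ∎

**Lemma 7.** *There is an absolute constant $c_0$ with the following property. Let $\Phi$ be a diffeomorphism of $\mathbb R^6$ with Jacobian one. Let $\mathcal K$ and $\Phi(\mathcal K)$ be compact subsets of $B_\delta\times\mathbb R^3$, and let $\tau\ge c_0\delta$. Then there are fields whose characteristic flows on $[0,\tau]$ keep $\mathcal K$ in $B_{2\delta}\times\mathbb R^3$ and whose time-$\tau$ maps converge to $\Phi$ in $C^\infty$ near $\mathcal K$.*

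**Proof.** Call a complete vector field $X$ on $\mathbb R^6$ *available* if, for every $s>0$, its time-$s$ map is a $C^\infty_{\rm loc}$ limit of time-$s$ maps of characteristic flows. Limits and convex combinations of the vector fields used below remain available, by the Lie–Trotter formula. Speeds are below one, so by subdividing time we can also follow the positions along the flow of $X$ uniformly.

*Step 1 – Plane waves.* Short strong electric pulses approximate the maps $p\mapsto p+a(x)$. Short strong uniform magnetic pulses approximate the rotation of $p$ about any fixed axis by the angle $\beta/\gamma(p)$, for any $\beta\in\mathbb R$. The inverse maps have the same form. Conjugation by such maps therefore preserves availability.

Let $k\ne0$ and $\hat k=k/|k|$, and let $e'\perp k$ be a unit vector. Conjugate free transport by the translation $p\mapsto p+\lambda\hat k$, followed by the rotation about $\hat k\times e'$ with $\beta=-\lambda^2|k|$. The angle is $-\lambda|k|+k\cdot p+O(1/\lambda)$, and the velocity before the rotation tends to $\hat k$. Let $\lambda\to\infty$ with $-\lambda|k|\equiv\varphi$ modulo $2\pi$. We find that
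$$\big(\cos(k\cdot p+\varphi)\hat k+\sin(k\cdot p+\varphi)e',\,0\big)$$
is available. Averaging over $\pm e'$ with suitable phases shows that $\cos(k\cdot p+\varphi)(e,0)$ is available for all $|e|\le\frac12$.

Conjugating by $p\mapsto p+Sx$ yields $\cos(\xi\cdot x+k\cdot p+\varphi)(e,e^*)$ with $\xi=S^Tk$ and $e^*=-Se$. For $k,e\neq0$, such a matrix $S$ exists iff $\xi\cdot e+k\cdot e^*=0$. The other cases are limits. So every divergence-free plane wave with $|e|\le\frac12$ is available.

*Step 2 – General vector fields.* Write a divergence-free $X\in C_c^\infty(\mathbb R^6)$ as a Fourier integral of such waves. Let $\|X\|_*$ be the integral of the lengths $|e|$ of their $x$-amplitudes. If $\|X\|_*<\frac12$, the Riemann sums are convex combinations of available waves. Hence $X$ is available.

*Step 3 – Dilation.* Let $D_h(x,p)=(hx,p/h)$. Pushing $X$ forward by $D_h$ multiplies $\|X\|_*$ by $h$. On $B_\varrho\times B_P$, the dilations are generated by the Hamiltonian $-x\cdot p\,\chi(x/\varrho,p/P)$, where $\chi$ is a fixed cutoff. Its vector field has $\|X\|_*=C\varrho$, whatever $P$ is. So $D_{1/2}$ and its inverse take time $C'\varrho$. Summing a geometric series, $D_h$ on $\mathcal K$ and $D_h^{-1}$ on $D_h\Phi(\mathcal K)$ each take time at most $2C'\delta$, for all $h=2^{-m}$.

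The map $\Phi$ is isotopic to the identity through volume preserving maps. Indeed, after a translation one can use $\Phi(sz)/s$ and the connectedness of $SL_6(\mathbb R)$. Cutting off a potential of the generator, we see that near $\mathcal K$ it is the time-one map of a time dependent divergence-free $X_s\in C_c^\infty$. For small $h$, Step 2 realizes $D_h\Phi D_h^{-1}$ in time $\delta$ and within $|x|<\delta$. Now use $\Phi=D_h^{-1}(D_h\Phi D_h^{-1})D_h$, and fill the remaining time with the available field $X=0$. ∎

**Proposition 8.** *Let $T>2R$. Let $(f_0,F_0)$ and $(f_1,F_1)$ be states with $f_1=f_0\circ\Phi^{-1}$, where $\Phi$ is a diffeomorphism with Jacobian one. Let $\delta$ be small. Then there are fields $G=G^0+G^1$ for which (2) has a solution on $[0,T]$ and*
$$\|f(T)-f_1\|_{L^1}+\|F(T)+G(T)-F_1\|_{L^2(\Omega)}$$
*is arbitrarily small. Here $G^0$ is a vacuum field with $G^0(0)=0$ on $B_{R+\delta}$, and $G^1=0$ on $\mathcal C_0\cup\mathcal C_T$.*

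**Proof.** Put $t_2=T-t_1$ and take $\delta$ so small that $t_2-t_1\ge c_0\delta$. On $[0,t_1]$ use Lemma 6. By time reversal, the same lemma gives a solution $(f^b,F^b)$ on $[t_2,T]$ ending at $(f_1,F_1)$, whose external field $G^b$ vanishes on $\mathcal C_T$. The functions $f(t_1)$ and $f^b(t_2)$ are supported in $|x|<\delta$ and differ by a diffeomorphism with Jacobian one. By Lemma 7 we can continue $f$ on $[t_1,t_2]$ so that $f(t_2)$ is as close to $f^b(t_2)$ in $C_c^\infty$ as we like.

On $[t_2,T]$, solve (2) with external field $G^b$, starting from $f(t_2)$ and the field $F^b(t_2)+(\nabla\Delta^{-1}(\rho_f-\rho_{f^b})(t_2),0)$. By Lemma 3(a), this solution $(f,F')$ exists and ends close to $(f_1,F_1)$. Let $F$ be the Maxwell field of $f$ on all of $[0,T]$ with $F(0)=F_0$. Then $(f,F)$ solves (2), with $G=G^b+F'-F$ on $[t_2,T]$.

The difference $F'-F$ solves the vacuum equations. Cutting off its vector potentials at time $T$, we obtain a vacuum field $G^0$ that equals $F'-F$ on $\mathcal C_T$ and has $\operatorname{supp}G^0(T)\subset B_{R+2\delta}$. By Huygens' principle, $G^0(0)=0$ for $|x|<T-R-2\delta$. Hence $G^0=0$ on $\mathcal C_0$. Put $G^1=G-G^0$. ∎

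## 4 Imitation of arbitrary fields by vacuum fields

### 4.1 Decomposition into beams

Let $U=\,]R+\delta/2,\;T-R-\delta/2[$. For a unit vector $n$ and $u\in U$, the null plane $t-n\cdot x=u$ misses $\overline\Omega$ at the times $0$ and $T$. A *beam* in direction $n$ is a field
$$E+iB=g(x-tn)\,\mathbf m,\qquad \mathbf m=e+i\,n\times e,\quad e\perp n,\quad g\in C_c^\infty(\{\xi:-n\cdot\xi\in U\};\mathbb C).$$
For $n=e_3$ it has the form $g(u,y)(e_1+ie_2)$, and $D=E_3=B_3=0$. A field of this form solves the vacuum equations iff $g$ is holomorphic in $\zeta=x_1+ix_2$.

**Lemma 9.** *For every $k$, the field $G^1$ is a limit in $L^1(0,T;C^k(\overline\Omega))$ of finite sums of beams.*

**Proof.** Let $\mathcal X$ be the closed span of the beams in $C^\infty(Q;\mathbb C^3)$. We claim that $t^jg(x-tn)\mathbf m\in\mathcal X$ for all $j\ge0$ and all beams.

Assume this for $j$ and take $n=e_3$, $\mathbf m=e_1+ie_2$. Rotate the frame so that $n$ moves towards $e_1$, or towards $e_2$, and differentiate with respect to the angle. This shows that $\mathcal X$ contains
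$$-t^{j+1}\partial_1g\,\mathbf m-t^jg\,e_3\qquad\text{and}\qquad -t^{j+1}\partial_2g\,\mathbf m-i\,t^jg\,e_3 .$$
The first field plus $i$ times the second is $-2t^{j+1}\partial_{\bar\zeta}g\,\mathbf m$. On $Q$, every beam amplitude has the form $\partial_{\bar\zeta}g$: take its Cauchy transform in $\zeta$ and cut off at large $|\zeta|$, which preserves the support in $u$. The claim follows.

By polynomial approximation in $t$, the space $\mathcal X$ contains $\varphi\mathbf m$ for every smooth $\varphi$ supported in $\{t-n\cdot x\in U\}$. After mollification in time, $G^1$ is supported where $[t-|x|,t+|x|]$ meets $U$. Each such point satisfies $t-n\cdot x\in U$ for an open set of directions $n$. The vectors $\mathbf m$ of three distinct directions span $\mathbb C^3$, since they represent three points of the nondegenerate conic $\mathbf m\cdot\mathbf m=0$. A partition of unity finishes the proof. ∎

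### 4.2 Vacuum pulses shielded by barriers

Let $\overline\Pi\subset\Omega$. Suppose that $\mu$ is the sum of a smooth function $\ge1$ on $Q$ and a smooth function $W(x)\ge0$ that tends to infinity at $\partial\Pi$. A bound on $\gamma$ then confines a characteristic to a compact subset of $\Pi\times\mathbb R^3$.

**Proposition 10.** *Let $G$ be a beam in direction $n$ and let $G^*$ be smooth. Suppose that (2) with $(\mu,G^*+G)$ has a solution $(\bar f,\bar F)$ on $[0,T]$. Then there are a vacuum field $\tilde G$ and a finite sum $I=\sum\alpha_j(x-tn)^2$, with real $\alpha_j\in C_c^\infty$, such that (2) with $(\mu+I,G^*+\tilde G)$ has a solution $(f,F)$ on $[0,T]$ whose output is arbitrarily close to that of $(\bar f,\bar F)$. Both $\tilde G$ and $I$ are supported in $\{t-n\cdot x\in U\}$.*

**Proof.** Let $n=e_3$ and $G=g(u,y)\mathbf m$. We choose three parameters in this order: a large integer $N$, a small $\varepsilon$, a small $\theta$. Constants $C$ depend on none of them, and constants $C_N$ depend only on $N$. A term $o(1)$ is arbitrarily small for fixed $N$ if first $\varepsilon$ and then $\theta$ are small.

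*Step 1 – Construction.* Put $u_k=k/N$ and $\tau_k=(u-u_k)/\varepsilon$. Fix $0\le\phi\in C_c^\infty(]0,1[)$ with integral one and define
$$d(u)=\frac1{N\varepsilon}\sum_{k\in\mathbb Z}\phi(\tau_k),\qquad \Sigma=\bigcup_{k\in\mathbb Z}\{|\tau_k|<4\}.$$
The function $d-1$ has a primitive $d_1$ with $|d_1|\le1/N$. From now on $k$ runs over the indices for which $u_k$ lies in a fixed compact subinterval of $U$ whose interior contains the $u$-support of $g$. For $i=1,2$ and $c\in\mathbb Z/N$ with $|c|\le R+1$, put $\eta_{i,c}=(x_i-c)/\varepsilon$.

The set where all $|\eta_{i,c}|\ge\frac12$ covers its part in $|y|\le R$ by finitely many disjoint closed squares. Their union has connected complement. By Runge's theorem there are polynomials $h_k(\zeta)$ with $|h_k-g(u_k,\cdot)|\le C/N$ on these squares. Define the vacuum field
$$\tilde G=\frac1{N\varepsilon}\sum_k\phi(\tau_k)h_k(\zeta)\,\mathbf m .$$
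Then
$$|\tilde G-d\,G|\le Cd/N\quad\text{on }Q\setminus\mathcal S,\qquad \mathcal S=\bigcup_{k,i,c}\{0\le\tau_k\le1,\ |\eta_{i,c}|\le\tfrac12\}. \tag{5}$$
On $\mathcal S$ we know only that $\tilde G$ is bounded independently of $\theta$.

Let $b_\theta$ be the square of a smooth function. We take it even, supported in $[-2,2]$ and nonincreasing on $[0,\infty[$, with $|b_\theta|+|b_\theta'|\le C$ and $b_\theta'\le-1$ on $[\theta,1]$. A tent with a rounded tip provides an example. Let $\chi\in C_c^\infty(]-4,4[;[0,1])$ equal one on $[-3,1]$. Put
$$I=\sum_{k,i,c}H_k\,\chi(\tau_k)^2\,b_\theta(\eta_{i,c}),$$
cut off far outside $Q$. It vanishes outside the set $\mathcal B=Q\cap\bigcup\{|\tau_k|<4,\ |\eta_{i,c}|<2\}$. This set has volume at most $C_N\varepsilon^2$ and boundary area at most $C_N\varepsilon$. The heights $H_k$ and a number $P_1$ are fixed in Step 3 and depend only on $N$.

Let $\delta F=F-\bar F$ and $v_1=P_1/\sqrt{1+P_1^2}$. Let $\Lambda(t)$ be the supremum of $\int_0^t|\delta F(s,X(s))|ds$ over all curves with $|\dot X|\le v_1$. We work on a time interval on which the solution exists and
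$$|\delta F|\le M,\qquad \Lambda\le\Lambda_0. \tag{6}$$
Here $\Lambda_0\le1$ is fixed in Step 2, and $M=M(N)$ in Step 4.

*Step 2 – Characteristics that avoid the barriers.* Let $\bar Y(t,z)$ be the initial value of the characteristic of $(\bar f,\bar F)$ through $(t,z)$. For a small fixed $\kappa$, the set $\mathcal T=\{\operatorname{dist}(\bar Y,\operatorname{supp}f_0)\le\kappa\}$ is compact. Let $P_0$ bound $\sqrt{\mu+|p|^2}$ on $\mathcal T$. We will have $P_1\ge P_0$.

Consider an arc $Z(s)$, $s\le t$, of a new characteristic that lies in $\mathcal T$ and avoids $\mathcal B$. By (5),
$$\frac d{ds}\bar Y(s,Z)=\nabla_p\bar Y\;L_v\big[\delta F+(d-1)G+O(d/N)\big].$$
Since $\dot u\ge1/C$, we have $\int d\,ds\le C$, so $Z$ has variation at most $C$. Write $d-1=\dot u^{-1}\frac d{ds}d_1(u)$ and integrate by parts. It follows that $\bar Y$ varies by at most $C(1/N+\Lambda(t))$ along the arc. We take $\Lambda_0$ small and $N$ large, so that this is less than $\kappa$. Then an arc that avoids $\mathcal B$ and meets $\operatorname{supp}\bar f$ stays in $\mathcal T$.

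Let $\mathcal E$ be the set of new characteristics that meet $\partial\mathcal B$ with $|p|\le P_0$. By Lemma 3(d) it has measure at most $C_N\varepsilon$. Call $(t,z)$ *good* if $(t,x)\notin\mathcal B$ and its characteristic is not in $\mathcal E$. Follow a good point of $\operatorname{supp}f$ forward from time zero, or a good point of $\operatorname{supp}\bar f$ backward. In both cases the characteristic lies in $\mathcal T$ and avoids $\mathcal B$ on $[0,t]$. Therefore
$$|f-\bar f|\le C(1/N+\Lambda(t))\,1_{\mathcal T}\qquad\text{at good points.}\tag{7}$$

*Step 3 – Characteristics that meet the barriers.* A characteristic starting in $\operatorname{supp}f_0$ is called *tame* until it meets $\mathcal S$, and *wild* afterwards. We claim that tame characteristics satisfy $\gamma\le P_1$, and that the wild ones have measure at most $C_N\theta$.

The slabs $|\tau_k|<4$ are crossed in the order of $k$. Outside them, $\gamma$ grows by at most a constant $C_1$ in total, because $\Lambda\le1$. Suppose that a tame characteristic enters slab $k$ with $\gamma\le\Gamma$. Then $1/(2\Gamma)\le\ell\le2\Gamma$ at entry. Let a prime denote $d/d\tau_k$, and let $\eta=\eta_{i,c}$ refer to the nearest grid line. While $\gamma\le P_1$, equations (4)–(6) give
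$$\ell'=O(\varepsilon),\qquad \eta'=\frac{p_i}\ell,\qquad \Big|p_i'+\frac{H_k\chi^2b_\theta'(\eta)}{2\ell}\Big|\le \frac CN+O(\varepsilon)\le2 .$$
The constants in $O(\varepsilon)$ depend only on $N$. Note that neither $\tilde G$ nor $I$ appears in the equation for $\ell$. It follows that $1/(3\Gamma)\le\ell\le3\Gamma$ and $|p_\perp|\le C\Gamma H_k$. Also $\mu$ changes by $O(\varepsilon)$. Hence $\gamma\le C_0\Gamma^3H_k^2$ in the slab, with $C_0\geq1$.

Starting from $\Gamma_k=P_0+C_1$ for the first slab, define
$$A_k=3\Gamma_k(\Gamma_k+17)^2,\qquad H_k=12\Gamma_kA_k,\qquad \Gamma_{k+1}=C_0\Gamma_k^3H_k^2+C_1 .$$
Let $P_1$ exceed all these $\Gamma_k$. A continuity argument proves the first claim.

For the second claim, drop the index $k$. If $-3\le\tau\le1$ and $\theta\le|\eta|\le1$, then $\operatorname{sgn}(\eta)\,p_i'\ge A$. We show that a tame characteristic cannot satisfy
$$\theta\le|\eta|\le\tfrac12\quad\text{and}\quad\eta p_i\le0\qquad\text{at a time }\tau\in[-2,1].\tag{8}$$
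Otherwise follow it backward. It moves away from the grid line and reaches $|\eta|=1$ within time $\sqrt{6\Gamma/A}\le1$. On the way $p_i^2/2$ grows by at least $A/(3\Gamma)$ per unit of $|\eta|$, so it arrives with $|p_i|\ge\sqrt{A/(3\Gamma)}=\Gamma+17$. Further back, $|p_i|$ decreases at a rate of at most 2, since $b_\theta$ is monotone. So $|p_i|>\Gamma$ at entry, which is impossible.

Now suppose that the characteristic first meets $\mathcal S$ at this grid line. Then $|\eta|\le\theta$ at $\tau=-1$. For if not, either $|\eta|>\frac12$ already, or the particle is receding by (8) and passes $|\eta|=\frac12$ before $\tau=0$. By (8) it cannot return in time. So every wild characteristic crosses one of the hypersurfaces $\{\tau_k=-1,\ |\eta_{i,c}|\le\theta\}$ with $|p|\le P_1$. Lemma 3(d) proves the second claim.

All forces due to $\tilde G$ and $I$, as well as $\partial_tI$, are bounded independently of $\theta$. So $\gamma$ and $a$ are bounded independently of $\theta$ on wild characteristics too. By Lemmata 3(d) and 4(a), their contribution to (3) tends to zero uniformly as $\theta\to0$.

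*Step 4 – The field.* Put $\sigma=1_{\mathcal B}+\int_{|p|\le P_1}1_{\mathcal E}\,dp$. Then $\sigma\le C_N$, and its integrals over backward light cones are at most $C_N\varepsilon$, by Lemmata 3(d) and 4(b). A characteristic spends time at most $C_N\varepsilon$ in $\Sigma$ with $|p|\le P_1$. Hence
$$\|\varepsilon^{-1}\sigma1_\Sigma\|_{L^1_{t,x}}\le C_N\varepsilon. \tag{9}$$

Subtract the representations (3) of $F$ and $\bar F$. The data terms cancel. At good points $v=\bar v$, and (5), (7) give
$$af-\bar a\bar f=(d-1)\,\bar f\,\partial_p\bar v\,L_{\bar v}G+O\big((1+d)(1/N+\Lambda)+|\delta F|\big).$$
We split off the first term on the right at all points, good or not. Its contribution to $\delta F$ is
$$\int_0^t\int_{S^2}\Xi\;r\,(d-1)\big(u-r(1+\omega_3)\big)\,d\omega\,dr,$$
where $\Xi$ is bounded by $C$ together with its $\omega$-derivatives. The factor $r(d-1)$ equals $-\partial_{\omega_3}d_1(u-r(1+\omega_3))$. Integration by parts along the meridians bounds this contribution by $C/N$.

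At the other points, the terms containing $\bar f$ and the tame terms containing $f$ are bounded by $C_N(1+M+\varepsilon^{-1}1_\Sigma)$. They live on the set counted by $\sigma$. By Lemma 4(a) they contribute at most $\Theta+o(1)$, where
$$\Theta=C_N\,\mathcal W_1[\varepsilon^{-1}\sigma1_\Sigma]$$
and $C_N$ does not depend on $M$. Using Lemma 4(b) for the terms containing $d$, we arrive at
$$|\delta F|\le \frac CN+C\int_0^t\Lambda\,ds+C\,\mathcal W_1|\delta F|+\Theta+o(1).\tag{10}$$

By Lemma 4(b), $\Theta$ is bounded by a constant depending only on $N$. We call this constant $M-1$. Although $\Theta$ need not be small, its integrals are. Lemma 4(c) and (9) give $\mathcal W_1\Theta\le C_N\varepsilon$. Along a curve with speed at most $v_1$, split at $r=\varrho=\sqrt\varepsilon$. Lemma 4(b), (d) and (9) give
$$\int\Theta(t,X(t))\,dt\le C_N(\varrho+\varepsilon/\varrho)=o(1).$$

*Step 5 – Conclusion.* Let $\lambda(t)=\sup_x(|\delta F|-\Theta)_+$. Then $\Lambda\le\int_0^t\lambda+o(1)$, and (10) yields $\lambda\le C/N+o(1)+C\int_0^t\lambda$. By Gronwall's lemma, $\lambda+\Lambda\le C/N$ once $\varepsilon$ and $\theta$ are small. For large $N$ this strictly improves (6). By Step 3, $\gamma$ is bounded on $\operatorname{supp}f$. So Lemma 3(c) and continuity extend the solution and (6) to $[0,T]$.

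Finally, (7) and the bound on the measure of $\mathcal E$ give $\|f(T)-\bar f(T)\|_{L^1}\le C/N+o(1)$. Moreover $\|\Theta(T)\|_{L^1}\le C_N\varepsilon$ by (9), and $\Theta\le M$. Thus $\|\delta F(T)\|_{L^2(\Omega)}\le C/N+o(1)$. Both $G$ and $\tilde G$ vanish on $\{T\}\times\Omega$, so the outputs are close. ∎

### 4.3 Barriers made of light

**Proposition 11.** *Let $\mu\ge1$ and $G$ be smooth on $Q$, and let $\Pi=\Omega$. Let $\alpha\in C_c^\infty(\mathbb R^3\setminus\overline\Omega)$ be real, with $\alpha(x-Tn)=0$ for $|x|<R'$. Suppose that (2) with $(\mu+\alpha(x-tn)^2,G)$ has a solution on $[0,T]$. Then there are vacuum fields $G^\varepsilon$, vanishing near $\{0\}\times\overline\Omega$, such that (2) with $(\mu,G+G^\varepsilon)$ has a solution on $[0,T]$ for small $\varepsilon$. Its output converges to that of the given solution as $\varepsilon\to0$.*

**Proof.** Let $n=e_3$, $\vartheta=u/\varepsilon$ and $\mathbf e(\vartheta)=(\cos\vartheta,\sin\vartheta,0)$. Write $\alpha$ for $\alpha(x-te_3)$. Brackets $\langle\cdot\rangle$ denote the mean over $\vartheta\in\mathbb R/2\pi\mathbb Z$.

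*Step 1 – The wave.* Put $\alpha_0=\alpha$ and solve $2i(\partial_t+\partial_3)\alpha_{k+1}=-\Box\alpha_k$ with zero initial values. All $\alpha_k$ are supported in $\operatorname{supp}\alpha$. The function $e^{iu/\varepsilon}\sum_{k\le20}\varepsilon^k\alpha_k$ solves the wave equation up to $\varepsilon^{20}e^{iu/\varepsilon}\Box\alpha_{20}$. So the exact solution $\psi^\varepsilon$ with the same Cauchy data differs from it by $O(\varepsilon)$ in $C^{14}$. Put
$$A^\varepsilon=\varepsilon\operatorname{curl}\operatorname{Re}\big(\psi^\varepsilon(1,-i,0)\big),\qquad G^\varepsilon=(-\partial_tA^\varepsilon,\operatorname{curl}A^\varepsilon).$$
This is a vacuum field, and it vanishes near $\{0\}\times\overline\Omega$. We have $A^\varepsilon=\alpha\mathbf e+\varepsilon a_1(t,x,\vartheta)+\dots$. Therefore $G^\varepsilon$ is the field of the potential $\alpha\mathbf e$ plus a remainder $K^\varepsilon(t,x,\vartheta)$. The remainder converges in $C^{12}$ to $K^0=(-\partial_\vartheta a_1,-e_3\times\partial_\vartheta a_1)$. Note that $\langle K^0\rangle=0$, and that $D=B_3=0$ for $K^0$.

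*Step 2 – The profile system.* Use $q=p_\perp+\alpha\mathbf e$ and $\ell$ as momentum variables. The field of $\alpha\mathbf e$ does not enter the equation for $\ell$ in (4). In the equation for $q$ it leaves only the bounded term $\nabla_y\alpha\,(\mathbf e\cdot p_\perp)/\ell$. We look for $\mathcal U=(f,F)$ with $\vartheta$ as an extra periodic variable, solving
$$
\begin{aligned}
\frac\gamma\ell\,\partial_tf+\frac p\ell\cdot\nabla_xf+\mathbf b\cdot\nabla_{q,\ell}f+\frac1\varepsilon\partial_\vartheta f&=0,\\
\partial_tF+(-\operatorname{curl}B,\operatorname{curl}E)+\frac1\varepsilon\mathbb M\,\partial_\vartheta F&=-\Big(\int pf\,\frac{dq\,d\ell}\ell,\;0\Big).
\end{aligned}\tag{11}
$$
Here $\mathbf b=d(q,\ell)/du$ is affine in $F+G+K^\varepsilon$, with smooth coefficients independent of $\varepsilon$. The matrix $\mathbb M(E,B)=(E+e_3\times B,\,B-e_3\times E)$ is symmetric. Setting $\vartheta=u/\varepsilon$ in a solution of (11) gives the solution of (2) that we want.

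System (11) is symmetric hyperbolic, and its singular terms have constant coefficients. They drop out of all energy estimates. Let $\|\mathcal U(t)\|_{12}$ be the $L^2$ norm of all derivatives up to order 12, time derivatives included. It is bounded at $t=0$ uniformly in $\varepsilon$, because for small times the wave does not meet the plasma and $\mathcal U$ does not depend on $\varepsilon$ or $\vartheta$.

The nonlinearity is quadratic, so every commutator term has a factor of order at most 6. Thus $\|\mathcal U\|_{12}$ stays uniformly bounded as long as the $C^6$ norm over $\Omega$ is bounded and $\operatorname{supp}f$ stays in a fixed compact subset of $\{x\in\Omega,\ \ell>0\}$. By Sobolev's inequality, $\mathcal U$ is then bounded in $C^8$.

*Step 3 – The limit.* Consider a $C^6_{\rm loc}$ limit of such solutions on a subinterval starting at $0$. It satisfies $\partial_\vartheta f=0$, and $\tilde F=F-\langle F\rangle$ lies in $\ker\mathbb M=\{D=E_3=B_3=0\}$. So the quantities $D$ and $B_3$ of the field $F+G+K^0$ do not depend on $\vartheta$. Moreover
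$$\langle p_\perp\rangle=q,\qquad 2\langle\gamma\rangle=\ell+\frac{\mu+\alpha^2+|q|^2}\ell,\qquad \langle\nabla_y\alpha\,(\mathbf e\cdot p_\perp)\rangle=-\tfrac12\nabla_y\alpha^2 ,$$
and $(\partial_t+\partial_3)\alpha^2=0$. Comparing with (4), we see that the mean of (11) is system (2) with mass $\mu+\alpha^2$. By uniqueness, $(f,\langle F\rangle)$ is the given solution.

Let $\mathbb P$ be the orthogonal projection onto $\ker\mathbb M$. Applying it to (11) gives $(\partial_t+\partial_3)\tilde F=-\mathbb P(j-\langle j\rangle,0)$ with zero data. This determines $\tilde F$ on $[0,T]$ and shows that it is supported in $\operatorname{supp}\alpha$. So there is only one possible limit $\mathcal U^0$, and it is smooth on $[0,T]$.

Let $T_\varepsilon\le T$ be the largest time up to which the $C^6$ norm of $\mathcal U$ over $\Omega$ exceeds that of $\mathcal U^0$ by at most one, and $\operatorname{supp}f$ stays in a fixed compact neighbourhood of the limiting support. By Step 2 and the Arzelà–Ascoli theorem, $\mathcal U-\mathcal U^0\to0$ in $C^6$ over $[0,T_\varepsilon]\times\Omega$. By the averaging theorem for ordinary differential equations, the characteristics converge uniformly as well. Hence $T_\varepsilon=T$ for small $\varepsilon$.

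On $\{T\}\times B_{R'}$ we have $\alpha=0$, $\tilde F=0$ and $G^\varepsilon\to0$. So the outputs converge. ∎

## 5 Controllability and confinement

**Theorem 12.** *Let $(f_0,F_0)$ and $(f_1,F_1)$ be states and let $T>2R$. The following are equivalent.*

(i) *$f_0$ and $f_1$ are equimeasurable.*

(ii) *For all $\varepsilon_0>0$ and $R'<R$ there is an admissible current $J$ such that the solution of (1) with datum $(f_0,F_0)$ satisfies*
$$\|f(T)-f_1\|_{L^1(\mathbb R^6)}+\|F(T)-F_1\|_{L^2(B_{R'})}<\varepsilon_0 .$$

*For every $T<2R$ there are states that satisfy (i) but not (ii).*

Since $\|f(T)\|_\infty=\|f_0\|_\infty$, the approximation of $f_1$ also holds in every $L^q$ with $q<\infty$.

**Proof.** The flow preserves volume, so $f(T)^*=f_0^*$, and (ii) implies (i). If $T<2R$, take $f_0\neq0$ supported near one pole of $\Omega$, and let $f_1$ be a translate supported near the opposite pole. Speeds are below one, so $f(T)$ and $f_1$ have disjoint supports for every $J$. It remains to prove (ii) from (i).

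*Step 1 – Arbitrary fields.* By Lemma 5 we may replace $f_1$ by a nearby function $f_0\circ\Phi^{-1}$, with support in a fixed compact subset of $\Omega\times\mathbb R^3$. We add to $F_1$ the Coulomb field of the change in charge density, which is small in $L^2$. Proposition 8, Lemma 9 and Lemma 3(a) then give a solution of (2) with $\mu=1$ that ends close to the target. Its external field is $G^0$ plus a finite sum of beams.

Let $f_0$ be supported in $|x|\le R_0<R$. Increase $R'$ so that this solution and $f_1$ are supported in $|x|<R'$, and so that $s=\sqrt{R^2-R'^2}$ satisfies $3s<R'-R_0$.

*Step 2 – Removing the beams.* Choose $R''\in\,]R',R[$ and finitely many unit vectors $\nu_j$ such that the polytope $\Pi=\bigcap_j\{\nu_j\cdot x<R''\}$ has its closure in $\Omega$. Put $W=\sum_jw(\nu_j\cdot x)^2$, where $w$ is smooth, vanishes on $]-\infty,R']$ and tends to infinity at $R''$. Replacing $\mu=1$ by $1+W$ does not change the solution.

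Apply Proposition 10 to each beam in turn. We obtain a solution on $[0,T]$ whose output is close to the target. Its external field is now a vacuum field that vanishes near $\{0\}\times\overline\Omega$. Its mass is $1+W$ plus finitely many terms $\alpha(x-tn)^2$, and each $\alpha$ satisfies the support conditions of Proposition 11.

*Step 3 – Removing the mass.* The support of this solution is compact in $[0,T]\times\Pi\times\mathbb R^3$. So we may change $w$ near $R''$ to a function $\tilde w\in C^\infty(\mathbb R)$ without changing the solution. Choose unit vectors $n_j\perp\nu_j$ and a smooth $\chi$ that vanishes on $]-\infty,3s/2]$ and equals one on $[2s,\infty[$. Replace $w(\nu_j\cdot x)$ by
$$\tilde w(\nu_j\cdot x)\,\chi(t-n_j\cdot x).$$
This is a function of $x-tn_j$, which we cut off far outside $Q$.

On $\overline\Omega\cap\{\nu_j\cdot x\ge R'\}$ we have $|n_j\cdot x|\le s$. So the new function vanishes near $\{0\}\times\overline\Omega$. Particles reach this cap only at times $t>3s$, when $\chi=1$ there. So the solution is unchanged.

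Now $\mu-1$ is a finite sum of terms to which Proposition 11 applies, and we remove them one at a time. The result is a solution with $\mu=1$ and a vacuum external field $G=(E_G,B_G)$ that vanishes near $\{0\}\times\overline\Omega$. Its output is close to the target. Since $f(T)$ and $f_1$ have the same integral, $\|f(T)-f_1\|_{L^1}$ is at most twice the $L^1$ error over $|x|<R'$.

*Step 4 – The current.* Choose $R_2\in\,]R,R_1[$ such that $G=0$ on $B_{R_2}$ for small times. Let $Y$ be the vector potential of $E_G$ given by the Poincaré lemma. Let $\chi\in C_c^\infty(B_{R_2})$ equal one near $\overline\Omega$, and put
$$\hat E=\operatorname{curl}(\chi Y),\qquad \hat B=-\int_0^t\operatorname{curl}\hat E\,ds,\qquad J=\operatorname{curl}\hat B-\partial_t\hat E .$$
Near $\overline\Omega$ we have $(\hat E,\hat B)=G$ and $J=0$. The current $J$ is divergence-free, is supported in $\Omega_c$ and vanishes for small times. The pair $(f,F+(\hat E,\hat B))$ solves (1) with datum $(f_0,F_0)$. Finally, cut $J$ off smoothly just before time $T$. By finite speed of propagation, this changes nothing in $Q$. ∎

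**Corollary 13.** *For every state there is a smooth divergence-free current, supported in $\Omega_c$, for which (1) has a global smooth solution with $\operatorname{supp}f(t)\subset\Omega\times\mathbb R^3$ for all $t\ge0$.*

**Proof.** Apply Theorem 12 on the intervals $[kT,(k+1)T]$, always with target $(f_0,F_0)$. The solution at time $kT$ is again a state, and it is equimeasurable with $f_0$. ∎

## 6 The optimal control problem of tracking type

We return to the question of [11]: how well can a desired distribution be matched at time $T$? Let $\|\cdot\|$ be any norm on the currents.

**Theorem 14.** *Let $(f_0,F_0)$ be a state, let $T>2R$ and let $0\le f_d\in C_c(\Omega\times\mathbb R^3)$. For $\lambda\ge0$ put*
$$m(\lambda)=\inf\Big\{\tfrac12\|f(T)-f_d\|_{L^2}^2+\tfrac\lambda2\|J\|^2\;:\;J\text{ admissible}\Big\}.$$
*Then $\lim_{\lambda\to0}m(\lambda)=m(0)=\frac12\|f_0^*-f_d^*\|_{L^2}^2$.*

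**Proof.** The lower bound follows from $f(T)^*=f_0^*$. By Lemma 5 it is almost attained by some $f_1=f_0\circ\Phi^{-1}$. Complete $f_1$ to a state by its Coulomb field and apply Theorem 12. This determines $m(0)$. For the limit, fix an almost optimal $J$ and let $\lambda\to0$. ∎

**Comment.** The proof gives no useful bound on the size or the frequency of the currents. We have not treated the borderline time $T=2R$, several species, or other shapes of the vessel.

## Appendix

**Proof of Lemma 3.** *Item* (a) is the usual $H^k$ energy method for a transport equation coupled to a symmetric hyperbolic system, as in [19]. The function $\mu$ enters only through smooth coefficients. The $H^k$ norm stays bounded as long as the $C^1$ norm is bounded and the support stays compact.

*Item* (b): Define $g(t,x,v)$ by $g\,dv=f\,dp$, and put $S=\partial_t+v\cdot\nabla_x$. Then $Sg=-\nabla_v\cdot(ag)$. The identity of [7, Thm. 3] expresses $F-F_{\rm data}$ as cone integrals of $g/r^2$ and $Sg/r$ against smooth kernels in $(\omega,v)$. It does not use the form of the force. Integration by parts in $v$ gives (3).

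*Item* (c): We follow [7]. On the compact set in question, $g$ is bounded and $|v|$ stays away from one. Moreover $a=a_0+a_1F$ with smooth coefficients. So (3) and Gronwall's lemma bound $F$. Differentiate (3) in $x$ and use
$$\partial_{y_i}=T_i+\frac{\omega_i}{1+v\cdot\omega}(S-v\cdot T),$$
where $T_i=\partial_{y_i}-\omega_i\partial_t$ is tangent to the cone. Integrate $T$ by parts in $y$, and $Sg$ by parts in $v$.

In the $k_1$-term do this only for $r>\varrho$. This bounds it by $C\varrho\sup_{s\le t}\|\nabla g(s)\|_\infty+C(1+|\log\varrho|)$. The $k_2$-term is bounded by $C+C\int_0^t\|\nabla_{t,x}F\|_\infty$, and Maxwell's equations control $\partial_tF$. Optimizing in $\varrho$ and using Gronwall's lemma gives
$$\|\nabla F(t)\|_\infty\le C\log\big(2+\sup_{s\le t}\|\nabla f(s)\|_\infty\big).$$
The Vlasov equation gives $\frac d{dt}\|\nabla f\|_\infty\le C(1+\|\nabla F\|_\infty)\|\nabla f\|_\infty$. Hence the $C^1$ norm stays bounded, and (a) applies.

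*Item* (d): The map from $\mathcal H\times B_P$ to initial values has Jacobian $|(1,v)\cdot\nu|\le2$, where $\nu$ is the unit normal of $\mathcal H$. The area formula gives the first assertion. On a backward light cone, parametrized by $(y,p)$, this map is injective and has Jacobian $1+v\cdot\omega\ge1/C(P)$. This gives the second. ∎

**Proof of Lemma 4.** For (a), split at $r=m^{1/3}$. For (b), use polar coordinates and $u(t-r,x+r\omega)=u-r(1+\omega_3)$. For (c), note that $\mathcal W_1=4\pi\Box^{-1}$, and that $\Box^{-2}$ has the kernel $\frac1{8\pi}1_{\{t>|x|\}}$. For (d), fix $y$ and substitute $s=t-|y-X(t)|$, whose derivative is at least $1-v_1$. ∎

**Proof of Lemma 5.** Approximation by permutations of cubes is standard, compare [3, 9]. The lower bound is the nonexpansivity of rearrangement.

For the upper bound, approximate $f$ and $g$ in $L^2$ by step functions on the same finite family of disjoint congruent closed cubes in $\mathcal O$. Permute the cubes so that the values of the two step functions are ordered alike. Their distance then equals the distance of their rearrangements.

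By the disc theorem, a diffeomorphism with compact support in $\mathcal O$ realizes this permutation by translations near each cube. The complement of the cubes is connected, and the Jacobian minus one has compact support and integral zero there. Moser's construction [13] corrects the map on this complement to a volume preserving one. ∎
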